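# Certified Path Tracking in Time Linear in the Quasi-Hyperbolic Length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a certified algorithm for following a regular zero of a parametric polynomial system. Its bit complexity is linear in the quasi-hyperbolic length of the path and softly quadratic in the logarithm of the condition number. On a Gaussian linear homotopy with $n$ equations of equal degree, it makes $\Theta(n)$ steps on average, whatever the degree. Under the strong exponential time hypothesis, the exponent of the length is optimal.

## 1 Introduction

Let $F_t:\mathbb C^n\to\mathbb C^n$ be a system that depends polynomially on $t$, and let $Z_t$ be the continuation of a regular zero of $F_0$. Guillemot and Lairez [12] gave an algorithm that turns an isolating box for $Z_0$ into one for $Z_1$, with all rounding errors accounted for. Their main theorem states that it is correct, and that it terminates exactly when the path stays regular and bounded on $[0,1]$. The proof is by compactness, and bounds neither the number of steps nor the precision. We study the cost of this problem.

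#### Contributions

Let $R(t)\le 1$ be the radius of the largest complex disc around $t$ on which $Z$ continues as a regular zero. We call $\ell=\int_0^1 \mathrm dt/R(t)$ the *quasi-hyperbolic length* of the path.

We give an algorithm with the same input, output and termination guarantee as in [12], and with no additional hypothesis (Theorem 4.1). At sufficient precision it makes $\Theta(\ell)$ steps, with absolute constants. The precision, and the order of the predictor, grow only logarithmically with the condition number near the path. For homotopies affine in $t$, the number of steps is within a constant factor of that of any tracker with constant Moore boxes. It can be exponentially smaller than that of any Moore box tracker with a predictor of fixed degree (Section 4.4).

For the linear homotopy between two Gaussian systems of $n$ equations of equal degree, we prove that $\mathbb E\,\ell=\Theta(n)$. The expected bit cost of tracking is $nN(\log N)^{O(1)}$, where $N$ is the number of coefficients (Theorem 5.1).

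One might hope to remove $\ell$, and to track in time polynomial in the input size and the logarithm of the condition number. We show that this would imply $\mathrm P=\mathrm{PSPACE}$. Even replacing $\ell$ by $\ell^{1-\epsilon}$ would refute the strong exponential time hypothesis (Section 6).

The results are theoretical. We have not implemented the algorithm or tuned its constants.

#### Related work

Trackers based on Krawczyk's operator appear in [9, 12, 14], and the use of Taylor models to enclose the path is due to van der Hoeven [14]. The closest complexity result is Lee's [18]. For a constant predictor and a homotopy affine in $t$, under an assumption on the speed of the path, he bounds the number of steps by a weighted length divided by the smallest box radius. He does not analyze the precision. In $\alpha$-theory, steps are counted by Shub's condition length [19], a bound achieved algorithmically in [2, 8]. These bounds depend polynomially on the conditioning.

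For Gaussian systems of degree at most $D$, the known average step counts are $O(nD^{3/2}N)$ [3] and $O(nD^{3/2}N^{1/2})$ [1] on linear paths. Lairez [17] obtains $O(n^4D^2)$ steps on rigid paths, with $O(n^6D^4N)$ arithmetic operations in total.

Steps proportional to the distance to the nearest singularity are classical for linear differential equations [7], and guide the uncertified tracker of [21]. Orders that grow with the accuracy are used for polynomial differential equations in [4]. For one polynomial in one variable, Shub and Smale [20] and Kim, Martens and Sutherland [16] derive average bounds from the geometry of a branched cover, and Section 5 is in the same spirit. PSPACE-hardness of a homotopy method is known for Brouwer functions given by circuits [11].

## 2 Data structures

### 2.1 Moore boxes

Let $\|\cdot\|$ denote the $\infty$-norm of $\mathbb C^n\simeq\mathbb R^{2n}$ and its operator norm, and let $B$ be its closed unit ball. For $\rho<1$, a *$\rho$-Moore box* for $f:\mathbb C^n\to\mathbb C^n$ is a triple $(x,r,A)$ such that
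$$\big\|-r^{-1}Af(x)+\big(I_n-A\,\mathrm df(x+ru)\big)v\big\|\le\rho\qquad\text{for all }u,v\in B.$$

**Theorem 2.1** ([12, Theorem 2.1 and its proof]). *Let $(x,r,A)$ be a $\rho$-Moore box for $f$. Then $f$ has exactly one zero in $x+rB$, called the associated zero, and it lies in $x+\rho rB$. The map $y\mapsto y-Af(y)$ is $\rho$-Lipschitz on $x+rB$ and sends it into $x+\rho rB$. For $y\in x+rB$,*
$$\|I_n-A\,\mathrm df(y)\|\le\rho,\qquad (1-\rho)\|\mathrm df(y)^{-1}\|\le\|A\|\le(1+\rho)\|\mathrm df(y)^{-1}\|.$$

### 2.2 Circuits

The system is given by an arithmetic circuit of size $S$ and depth $\delta$, with binary additions and multiplications, that computes both $F_t(x)$ and the Jacobian matrix $\mathrm dF_t(x)$. Its constants are complex numbers whose binary digits can be read. Costs are counted in bit operations on a random access machine, and $\tilde O$ hides polylogarithmic factors.

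The *condition number* $\kappa(t,x)$ is the maximum of $2$, the moduli of all node values at $(t,x)$, and the moduli of the entries of $\mathrm dF_t(x)^{-1}$. It is infinite when $\mathrm dF_t(x)$ is singular.

In the next lemma, a circuit is evaluated in a commutative complex Banach algebra, and vectors carry the maximum norm $|\cdot|$.

**Lemma 2.2.** *Consider a circuit of depth at most $k$. Let $M\ge1$, $\Lambda=(32M)^k$ and $\epsilon\le1/\Lambda$. Suppose that an error of norm at most $\epsilon$ is added at each node, inputs included.*

1. *If the exact node values have norm at most $2M$, then each computed value is within $\Lambda\epsilon$ of the exact one.*
2. *Suppose that the circuit computes a map $\Phi$ with $\Phi(a)=a$ and $\mathrm d\Phi(a)=0$, and that the node values at $a$ have norm at most $M$. If $|u|\le1/\Lambda$, then the computed value of $\Phi(a+u)$ is within $(\Lambda|u|)^2+\Lambda\epsilon$ of $a$.*

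*Proof.* If the operands of a node have errors at most $e$, with $\epsilon\le e\le1$, then the result has error at most $4Me+e^2+\epsilon\le6Me$. Induction on the depth gives (1).

By (1), the holomorphic map $z\mapsto\Phi(a+zu/|u|)-a$ is bounded by $1$ on $|z|\le1/\Lambda$. It vanishes to order two at $0$, so Schwarz's lemma gives $|\Phi(a+u)-a|\le(\Lambda|u|)^2$. The node values at $a+u$ have norm at most $M+1$, so (1) bounds the effect of the added errors. ∎

### 2.3 Taylor models

For a series $\varphi=\sum\varphi_k\eta^k$, put $|\varphi|=\sum|\varphi_k|$ and $|\varphi|_+=\sum(|\operatorname{Re}\varphi_k|+|\operatorname{Im}\varphi_k|)$. Then $|\varphi|\le|\varphi|_+\le2|\varphi|$.

Fix an order $\nu$ and a word length $w$. A *Taylor model* is a pair $(P,e)$, where $P$ is a polynomial of degree less than $\nu$ over $2^{-w}\mathbb Z[i]$ and $e\in2^{-w}\mathbb N$. It *encloses* every function that differs from $P$ by at most $e$ on the closed complex unit disc. Its *magnitude* is $\operatorname{mag}(P,e)=|P|_++e$, and for a matrix of models we take the maximum over the entries. Its *distance* to a series $\varphi$ is $|P-\varphi|+e$.

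Models are added componentwise. Their product is
$$(P,e)(Q,f)=\big(T,\ |PQ-T|_++|P|_+f+|Q|_+e+ef\big),$$
where $T$ is $PQ\bmod\eta^\nu$ rounded to nearest, and the second component is rounded up. Both operations preserve enclosure.

**Lemma 2.3.** *Let $k,M,\Lambda$ be as in Lemma 2.2, and let $\nu2^{-w}\le\epsilon\le1/\Lambda$. Suppose that each exact node value is a series $\varphi$ with $|\varphi|\le M$ and $\sum_{j\ge\nu}|\varphi_j|\le\epsilon$. If the models of the inputs and constants are at distance at most $\epsilon$ from the exact values, then every computed model is at distance at most $\Lambda\epsilon$ from the exact value.*

*Proof.* Let two operands be at distance at most $d$ from $\varphi$ and $\psi$, with $\epsilon\le d\le1$. Their sum is at distance at most $2d$ from $\varphi+\psi$. For their product, $|PQ-\varphi\psi|\le3Md$. Hence $|PQ-T|\le3Md+2\epsilon\le5Md$ and $|T-\varphi\psi|\le8Md$. The second component is at most $10Md+8Md+2d$. The distance is therefore at most $28Md$, and we conclude by induction. ∎

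## 3 Certification of one step

### 3.1 Algorithm

Given a precision $p\ge8$, put $\theta=2^{-p}$ and $w=15p$, and let $\nu$ be the least power of two with $\nu\ge8p$. Then $\nu2^{-w}\le\theta^{14}$.

We use the inverse-free Newton map of Ulm and Hald [13]:
$$\mathcal N_t(x,U)=\Big(x',\ U+U\big(I_n-\mathrm dF_t(x')\,U\big)\Big),\qquad x'=x-UF_t(x).$$
If $F_t(x)=0$ and $U=\mathrm dF_t(x)^{-1}$, direct differentiation shows that $(x,U)$ is a fixed point at which the derivative of $\mathcal N_t$ vanishes. This holds over any commutative algebra.

```
Algorithm 1. One step at precision p
input   dyadic t and h; (x, r, A), a 7/8-Moore box for F_t
output  a Moore box for F_{t+h}, or "fail"

def step(p, t, h, x, r, A):
1   y ← x;  repeat 80p times:  y ← y − A·F_t(y)
2   U ← A;  repeat 80p times:  U ← U + A·(I − dF_t(y)·U)
3   τ ← t + 2hη;  (X, Y) ← (y, U)
4   for m = 2, 4, 8, ..., ν:
5       repeat twice:  (X, Y) ← N_τ(X, Y) mod η^m
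6   V ← Y·F_τ(X)                  # Taylor models (X, 0) and (Y, 0)
7   W ← I − Y·dF_τ(X)             # Taylor models (X, 2θ³) and (Y, 0)
8   if mag(V)/θ³ + 2n·mag(W) ≤ 1/16 and ‖X(0) − x‖ + θ³/16 ≤ r:
9       return (X(1/2), θ³, Y(1/2))
10  return "fail"
```

Lines 1–5 are unverified. They round every node, inputs included, to $2^{-w}\mathbb Z[i]$. Lines 6–8 are rigorous: $\tau$, the constants, $x$ and $r$ are enclosed to accuracy $O(2^{-w})$. Line 9 is exact. The algorithm fails as soon as a node has a coefficient or error term larger than $2^w$ in modulus.

Unlike in [12], the matrix $Y$ varies along the step, the radius of the box is deliberately tiny, and the certificate covers a complex disc.

### 3.2 Analysis

For $K\ge2$, put
$$p_K=\big\lceil c\,(\delta+\log_22n)\log_2(2nK)\big\rceil,$$
where $c$ is an absolute constant fixed below.

**Theorem 3.1.** *Let $\zeta$ be the zero associated with the input box of Algorithm 1.*

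1. *The algorithm costs $\tilde O((S+n^3)p^2)$.*
2. *If it succeeds, then $\zeta$ continues holomorphically, as a regular zero $Z_s$ of $F_s$, to the disc $|s-t|<2h$. The output is a $\frac1{16}$-Moore box for $F_{t+h}$ with associated zero $Z_{t+h}$.*
3. *Suppose that $\zeta$ continues holomorphically to $|s-t|<4h$ with $\kappa(s,Z_s)\le K$. Suppose also that $p\ge p_K$, that $r\ge\theta^3$, and that the node values on $\{t\}\times(x+rB)$ have modulus at most $2K$. Then the algorithm succeeds.*

All the circuits involved have size $O(S+n^3)$. They are evaluated $O(p)$ times on numbers of $O(p)$ bits, and $O(\log p)$ times on polynomials of degree $O(p)$ with such coefficients. Fast multiplication gives (1).

For (2), the first test shows that $(X(\eta),\theta^3,Y(\eta))$ is a $\frac1{16}$-Moore box for $F_{t+2h\eta}$ whenever $|\eta|\le1$. Its associated zero is regular, unique in the box, and interior to it. By the implicit function theorem, it is holomorphic in $\eta$. The second test places its value at $\eta=0$ in $x+rB$, so that value is $\zeta$.

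We now assume the hypotheses of (3), and write $J_s=\mathrm dF_s(Z_s)$. With balanced sums, the circuits of Algorithm 1 have depth at most some $k=O(\delta+\log2n)$, with $k\ge2$. Theorem 2.1 gives $\|A\|\le4nK$, and $\|\mathrm dF_t(y)^{-1}\|\le32nK$ on the box. So there is $M=(2nK)^{O(1)}$, with $M\ge 2nK$, such that $M/2$ bounds the exact node values in both of the following situations:

- in Lines 1–2, when $y\in x+rB$ and the entries of $U$ are $O(nK)$;
- in Lines 5–7, at $(s,Z_s,J_s^{-1})$, for $|s-t|<4h$.

We choose $c$ so that $\Lambda=(32M)^k\le1/\theta$.

**Lemma 3.2.** *After Line 2, the entries of $(y,U)$ are within $\theta^6$ of those of $(\zeta,J_t^{-1})$.*

*Proof.* By Lemma 2.2(1), an iteration of Line 1 commits an error of at most $\theta^{13}\le r/8$. By Theorem 2.1, $y$ stays in the box, and each iteration multiplies $\|y-\zeta\|$ by at most $\frac78$ before adding this error. Since $(\frac78)^{80p}\le\theta^{15}$ and $r\le2K$, we end with $\|y-\zeta\|\le9\theta^{13}$.

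Put $J=\mathrm dF_t(y)$. An exact iteration of Line 2 multiplies $U-J^{-1}$ on the left by $I_n-AJ$, whose norm is at most $\frac78$. So the entries of $U$ stay $O(nK)$, and each column ends within $9\theta^{13}$ of the corresponding column of $J^{-1}$. By Lemma 2.2(1), the entries of $J-J_t$ are at most $13\theta^{12}$. Those of $J^{-1}-J_t^{-1}=J^{-1}(J_t-J)J_t^{-1}$ are then at most $416n^3K^2\theta^{12}\le\theta^{10}$. ∎

Let $a=(Z_\tau,J_\tau^{-1})$, a vector of power series in $\eta$. The exact node values at $a$ are holomorphic and bounded by $M/2$ on $|\eta|<2$. By Cauchy's estimates, they have norm at most $M$, and their tails from degree $\nu$ have norm at most $M2^{-\nu}\le\theta^7$.

**Lemma 3.3.** *After the pass with index $m$, we have $|(X,Y)-(a\bmod\eta^m)|\le\theta^6$.*

*Proof.* Lemma 3.2 is the case $m=1$. Assume the claim for $m/2$, and equip $\mathbb C[\eta]/(\eta^m)$ with the norm
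$$|P|'=\sum_{j<m/2}|P_j|+\theta^6\sum_{m/2\le j<m}|P_j|.$$
This is an algebra norm, because the product of two terms of degree at least $m/2$ is zero. In this norm, the missing coefficients are only a small perturbation: the error at the start of the pass is at most $\theta^6+M\theta^6\le\theta^5$.

By Lemma 2.2(2), the error after one iteration is at most $\theta^8+\theta^{13}\le2\theta^8$. After two, it is at most $4\theta^{14}+\theta^{13}\le\theta^{12}$. The claim follows from $|P|\le\theta^{-6}|P|'$. All coefficients met are at most $3M\theta^{-6}$, so there is no overflow. ∎

The inputs of Line 6 are thus at distance at most $2\theta^6$ from $a$, and those of Line 7 are at distance at most $3\theta^3$. The exact values of $V$ and $W$ at $a$ are zero. Lemma 2.3 gives $\operatorname{mag}V\le4\theta^5$ and $\operatorname{mag}W\le6\theta^2$, so the first test holds. For the second,
$$\|X(0)-x\|+\tfrac1{16}\theta^3\le\theta^6+\tfrac78r+\tfrac1{16}\theta^3\le r-\tfrac1{32}\theta^3.$$
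This proves Theorem 3.1.

## 4 Path tracking

### 4.1 Setting

The input is the circuit and a $\frac78$-Moore box $(x_0,r_0,A_0)$ for $F_0$. Let $I\subseteq\mathbb R$ be the maximal open interval containing $0$ on which the associated zero continues as a regular zero $Z_t$. Let $\kappa_0$ be the maximum of $2$, $1/r_0$, and the moduli of the node values on $\{0\}\times(x_0+r_0B)$.

Suppose that $1\in I$, and let $K\in[2,\infty]$. For $t\in[0,1]$, let $R_K(t)$ be the largest $R\in[0,1]$ such that $Z$ extends holomorphically to $|s-t|<R$, with $\kappa(s,Z_s)$ finite and at most $K$. Put
$$\ell_K=\int_0^1\frac{\mathrm dt}{R_K(t)}\ \ge1,\qquad R=R_\infty,\qquad\ell=\ell_\infty .$$
The function $R_K$ is $1$-Lipschitz, so $\ell_K$ is finite exactly when $R_K$ has no zero. By compactness, this is the case for large $K$. As $K\to\infty$, $\ell_K$ decreases to $\ell$.

### 4.2 Algorithm

```
Algorithm 2. Path tracking
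input   (x, r, A), a 7/8-Moore box for F_0
output  a Moore box for F_1

def run(p, t, h, box):
1   out ← step(p, t, h, box)
2   if out ≠ "fail":  return out
3   return run(p, t + h/2, h/2, run(p, t, h/2, box))

def track(box):
4   for k = 4, 5, 6, ...:
5       for j ≥ 3 with j² ≤ 2^k:
6           execute run(2^j, 0, 1, box) for 2^k/j² operations
7           if it has finished:  return its result
```

A call to `step` is an *attempt*, and a successful attempt is a *step*. The current dyadic interval is stored as a binary word. Updating it has constant amortized cost, and `step` reads only its first $O(p)$ letters.

### 4.3 Analysis

**Theorem 4.1.** *Algorithm 2 terminates if and only if $1\in I$. It then returns a $\frac1{16}$-Moore box for $F_1$ with associated zero $Z_1$. Moreover, the following hold for every finite $K\ge\kappa_0$ with $\ell_K<\infty$.*

1. *At any precision $p\ge p_K$, the call* `run(p, 0, 1, box)` *makes fewer than $20\ell_K$ attempts, and its number $m$ of steps satisfies $\ell-1\le m\le10\ell_K$.*
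2. *Algorithm 2, which is not given $K$, has bit complexity*
$$\ell_K\cdot\tilde O\big((S+n^3)\,p_K^2\big),\qquad p_K=O\big((\delta+\log2n)\log(nK)\big).$$

*Proof.* By Theorem 3.1(2) and induction, after a step ending at time $t$ we have $[0,t]\subset I$, and the current box is associated with $Z_t$. So a run can finish only if $1\in I$, and its output is then correct.

Let $p\ge p_K$. Every box met satisfies the hypotheses on the box in Theorem 3.1(3). For the first box, this follows from $K\ge\kappa_0$. A later box has radius $\theta^3$, and each of its coordinates is within $2\theta^3$ of that of $Z_t$. Since $\kappa(t,Z_t)\le K$, Lemma 2.2(1) bounds its node values by $2K$. Hence an attempt on $[t,t+h]$ can fail only if $R_K(t)<4h$.

The attempts form a binary tree, which is finite because $\min R_K>0$. Its leaves are the steps. We count them by continuous amortization [6]. A leaf of length $h$ other than the root has a failed parent, of length $2h$ and with left endpoint $t$ such that $R_K(t)<8h$. So $R_K\le10h$ on the leaf, which contributes at least $\frac1{10}$ to $\ell_K$. Thus $m\le10\ell_K$, and there are $2m-1$ attempts.

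Conversely, after a step on $[t,t+h]$, Theorem 3.1(2) gives $R(t+u)\ge\min(1,2h-u)$ for $0\le u\le h$. This step contributes at most $\ln2+h$ to $\ell$. Summing gives $\ell\le m+1$, which proves (1).

Let $2^j$ be the least power of two with $2^j\ge p_K$. By Theorem 3.1(1), the run at this precision costs $C=\ell_K\tilde O((S+n^3)p_K^2)$. Round $k$ of `track` costs $O(2^k)$, and `track` stops once $2^k\ge j^2C$. This proves (2). If $1\in I$, some finite $K\ge\kappa_0$ has $\ell_K<\infty$, so the algorithm terminates. ∎

### 4.4 Comparison with predictors of fixed degree

*Remark 4.2.* Let $F$ be affine in $t$. Suppose that $[0,1]$ is covered by $m$ intervals, each with a single $\frac78$-Moore box for $Z_t$ valid on the whole interval. This is what [12, Algorithm 3] produces, as does [18] with the same contraction factor. Then $\ell\le40m$.

Indeed, the vector in the definition of a Moore box is affine in $t$. On an interval of length $h$, its slope has norm at most $7/(4h)$. At complex distance at most $h/40$ from the interval, its norm is therefore at most $\frac78+\frac{7\sqrt2}{160}<\frac{15}{16}$. So $R\ge h/40$ on the interval. By Theorem 2.1, we also get $\ell_K\le40m$ whenever $K$ bounds $16\|A\|$ and the node values on these enlarged regions.

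*Remark 4.3.* For small $\epsilon>0$, consider
$$F_t(x,y)=\big((x^2-1-y)^2-\epsilon^2,\ y-t\big),\qquad Z_t=\big(\sqrt{1+t+\epsilon},\,t\big).$$
For some $K=O(1/\epsilon)$ we have $R_K\ge\frac12$. So at most $20$ steps suffice, at precision $O(\log(1/\epsilon))$.

On the other hand, a $\frac78$-Moore box for $Z_t$ must exclude the zero $(\sqrt{1+t-\epsilon},t)$. Its radius is then $O(\epsilon)$, and its center is within $O(\epsilon)$ of $Z_t$. Each derivative of $\sqrt{1+t+\epsilon}$ is bounded away from zero on $[0,1]$. So if the centers follow polynomials of fixed degree $d$, there must be $\Omega_d(\epsilon^{-1/(d+1)})$ steps. This applies to the constant, tangent and Hermite predictors of [12].

## 5 Random linear homotopies

### 5.1 Setting

Fix degrees $d_1,\dots,d_n\ge2$, and put
$$D=\max_i d_i,\quad\mathcal D=\prod_i d_i,\quad N=\sum_i\binom{n+d_i}{n},\quad\beta=\Big(\sum_i d_i\Big)\Big(\sum_i\frac1{d_i}\Big).$$
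We have $n^2\le\beta\le n^2D$, and $\beta=n^2$ when the degrees are equal.

For $z\in\mathbb C^{n+1}$, let $w_\alpha=(|\alpha|!/\alpha!)^{1/2}z^\alpha$. A *Gaussian form* of degree $d$ is a sum $\sum_{|\alpha|=d}c_\alpha w_\alpha$ with independent standard complex Gaussian coefficients. Let $f$ and $g$ be systems of Gaussian forms of degrees $d_1,\dots,d_n$, and let $q$ be a Gaussian form of degree $D$, all independent. We track a uniformly chosen zero of
$$F_t(z)=\big(q(z)-1,\ (1-t)g(z)+tf(z)\big).$$
The first equation only selects a representative of the projective zero. It keeps $\|z\|_2^D$ of moderate size, which a linear equation would not do.

We use the circuit of Lemma 5.4 below. We assume that the start box satisfies $\log\kappa_0\le(\log N)^{O(1)}\log\kappa(0,Z_0)$. By Lemma 2.2(1), such a box is obtained by rounding $Z_0$ and $\mathrm dF_0(Z_0)^{-1}$ and taking radius $\theta^3$, at precision $p_{\kappa(0,Z_0)}$.

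**Theorem 5.1.** *Almost surely $1\in I$, and the following hold.*

1. *$\mathbb E\,\ell\le9\sqrt\beta$.*
2. *If the degrees are equal, then $\mathbb E\,\ell\ge c'n$ for an absolute constant $c'>0$.*
3. *There is a random $p^*$ with $\mathbb E\,p^*=(\log N)^{O(1)}$ such that every run at precision $p\ge p^*$ makes between $\ell-1$ and $20\ell$ steps. The expected bit complexity of Algorithm 2 is at most $\sqrt\beta\,N(\log N)^{O(1)}$.*

We use the following result of Beltrán and Pardo ([3]; see also [5, Chapter 17]). Let $\zeta$ be a unit representative, with uniform phase, of a uniformly chosen zero of $g$. Then
$$L=\operatorname{diag}(d_i^{-1/2})\,\mathrm dg(\zeta)$$
is a standard Gaussian $n\times(n+1)$ matrix. Given $(L,\zeta)$, the system $g$ is standard Gaussian in the affine space of systems with this value and derivative at $\zeta$. This description lets one sample the start pair, so Theorem 5.1 bounds the continuation phase of the usual randomized solution of Smale's 17th problem.

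Let $\lambda_j$ be the distance from row $j$ of $L$ to the span of the other rows. The pseudo-inverse satisfies $\|L^\dagger\|_F^2=\sum_j\lambda_j^{-2}$. Each $\lambda_j$ is the norm of a standard Gaussian vector of $\mathbb C^2$. Hence, using the Cauchy–Schwarz inequality for the second bound,
$$\mathbb E\|L^\dagger\|_F^2=n,\qquad\mathbb E\|L^\dagger\|_F^{-2}\le n^{-2}\sum_j\mathbb E\lambda_j^2=2/n.\tag{1}$$

### 5.2 Counting branch points

Let $\mathcal C\subset\mathbb P^1\times\mathbb P^n$ be the curve $ug(z)+vf(z)=0$. It is connected, as a complete intersection of ample divisors, and almost surely smooth by Bertini's theorem. The projection $\pi:\mathcal C\to\mathbb P^1$ has degree $\mathcal D$. Let $\Sigma\subset\mathcal C$ be the almost surely finite set of ramification points and zeros of $q$. Let $e_Q$ denote the ramification index at $Q$.

**Lemma 5.2.** *We have $\sum_{Q\in\Sigma}e_Q\le5\beta\mathcal D$.*

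*Proof.* On $\mathcal C$, the hyperplane classes $H_1$ and $H_2$ of the two factors have degrees $\mathcal D$ and $\mathcal D\sum1/d_i$. By adjunction, the canonical class is $(n-2)H_1+(\sum d_i-n-1)H_2$. The ramification divisor is this class plus $2H_1$, so its degree is at most $(n+\beta)\mathcal D\le2\beta\mathcal D$. The form $q$ has at most $D\deg H_2\le\beta\mathcal D$ zeros. Finally, $e_Q\le2(e_Q-1)$ at a ramification point. ∎

Give $\mathbb P^1$ the metric of the unit sphere, and pull it back to $\mathcal C$. For $P\notin\Sigma$, let $\hat R(P)\le1$ be the largest radius of a disc around $\pi(P)$ that carries a holomorphic section of $\pi$ through $P$ avoiding $\Sigma$.

Over a disc, such sections correspond to holomorphic regular zeros of $F$, up to a $D$-th root of unity. In the coordinate $[1-t:t]$, the line element is $2|\mathrm dt|/(|1-t|^2+|t|^2)$. For $|t|\le2$, this lies between $\frac2{13}|\mathrm dt|$ and $4|\mathrm dt|$. Writing $P_t\in\mathcal C$ for the point defined by $Z_t$, we get
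$$\tfrac14\hat R(P_t)\le R(t)\le7\hat R(P_t).\tag{2}$$

The group $U(2)$ acts on $(g,f)$, preserves its law, and acts transitively on $\mathbb P^1$ by isometries. This has two consequences.

First, the expected counting measure of $\pi(\Sigma)$ is a multiple of area. So $\pi(\Sigma)$ almost surely misses the segment $[0,1]$. Then $1\in I$, and $P_t$ is uniform in its fiber.

Second, if $\varphi\ge0$ is a function on $\mathcal C$ defined in a $U(2)$-invariant way, then
$$\mathbb E\,\varphi(P_t)=\frac1{4\pi\mathcal D}\,\mathbb E\int_{\mathcal C}\varphi .\tag{3}$$
The same formula holds over any other fixed point of $\mathbb P^1$.

**Lemma 5.3.** *For $t\in[0,1]$ and $r>0$, we have $\mathbb P(R(t)<r)\le20\beta r^2$.*

*Proof.* Let $\hat R(P)<r\le1$. Since $\pi$ is finite, the section through $P$ extends continuously to the closed disc of radius $\hat R(P)$. By maximality, it sends some boundary point to a point $Q\in\Sigma$. So $P$ is the endpoint of a lift, starting at $Q$, of a geodesic segment of length less than $r$. This lift avoids $\Sigma$ after its starting point.

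A segment issued from $\pi(Q)$ has at most $e_Q$ such lifts. Therefore $\{\hat R<r\}$ has area at most $\pi r^2\sum e_Q$. By (3) and Lemma 5.2, $\mathbb P(\hat R(P_t)<r)\le\frac54\beta r^2$. For $r\le\frac14$, the claim follows from (2). For larger $r$, it is trivial. ∎

Integrating this tail bound gives
$$\mathbb E\,R(t)^{-1}\le2\sqrt{20\beta}<9\sqrt\beta,\qquad\mathbb E\,R(t)^{-3/2}\le4(20\beta)^{3/4}.\tag{4}$$
This proves Theorem 5.1(1).

### 5.3 The matching lower bound

Assume that all degrees equal $d$. In this subsection, $C$ denotes absolute constants. The idea is that a large $\hat R$ would force the second derivative of the path to be small compared with the first.

For $P\notin\Sigma$, take a coordinate $y$ centered at $\pi(P)$ with line element $2|\mathrm dy|/(1+|y|^2)$. Let $Z(y)$ be a local solution through $P$ with $q(Z)=1$. The numbers $v(P)=\|Z'(0)\|_2$ and $a(P)=\|Z''(0)\|_2$ do not depend on these choices.

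Let $B_P\subset\mathcal C$ be the image, under the section through $P$, of the disc of radius $\hat R(P)/2$. It covers $|y|<\hat R(P)/4$. Cauchy's estimate on $|y|=\hat R(P)/8$ and the subharmonicity of $\|Z'\|_2^{1/2}$ give
$$\big(\hat R(P)\,a(P)\big)^{1/2}\le C\hat R(P)^{-2}\int_{B_P}v^{1/2}.$$
If $Q\in B_P$, then $\frac12\hat R(P)\le\hat R(Q)\le\frac32\hat R(P)$, and $P$ lies on the section through $Q$ over the disc of radius $\hat R(Q)$. So for fixed $Q$, these points $P$ fill an area of at most $\pi\hat R(Q)^2$. Integrating over $P$, exchanging the integrals and using (3), we obtain
$$\mathbb E(\hat Ra)^{1/2}\le C\,\mathbb E\,v^{1/2}.\tag{5}$$

We compute at $y=0$ on the pencil $g+yf$. Let $\zeta(y)\in\zeta+\zeta^\perp$ be the local zero. Its derivatives at $0$ are
$$\zeta'=-d^{-1/2}L^\dagger f(\zeta),\qquad\zeta''=-d^{-1/2}L^\dagger\big(\mathrm d^2g(\zeta)(\zeta',\zeta')+2\,\mathrm df(\zeta)\zeta'\big).$$
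We have $Z(y)=\chi(y)\zeta(y)$ with $\chi=q(\zeta(y))^{-1/d}$. Write $q(\zeta)=\gamma$ and $\mathrm dq(\zeta)\zeta'=\sqrt d\,\|\zeta'\|_2\gamma'$. Given $(f,g,\zeta)$, the variables $\gamma$ and $\gamma'$ are independent standard Gaussians. Since
$$v\le|\gamma|^{-1/d}\,\|\zeta'\|_2\,\big(1+|\gamma'/\gamma|\big),$$
and $\mathbb E\|\zeta'\|_2^2=n/d$ by (1), we get
$$\mathbb E\,v^{1/2}\le C(n/d)^{1/4}.\tag{6}$$

To bound $a$ from below, note that a complex Gaussian vector $\xi$, with any mean and with covariance of trace $\sigma^2$, satisfies $\mathbb E\|\xi\|_2^{-1}\le\sqrt\pi/\sigma$. Indeed, diagonalizing and using the convexity of $x^{-1/2}$ reduces this to the scalar bound $\mathbb E|\gamma+m|^{-1}\le\mathbb E|\gamma|^{-1}=\sqrt\pi$.

Given $(L,\zeta,f,q)$, the entries of $\mathrm d^2g(\zeta)(\zeta',\zeta')$ are independent Gaussians of variance $2d(d-1)\|\zeta'\|_2^4$. The projection of $Z''(0)$ on $\zeta^\perp$ is $\chi\zeta''+2\chi'\zeta'$. It is thus conditionally Gaussian, with
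$$\sigma^2=2(d-1)\,|\gamma|^{-2/d}\,\|\zeta'\|_2^4\,\|L^\dagger\|_F^2 .$$
Applying the Gaussian bound to this projection, then to $\zeta'$ given $(L,\zeta)$, and finally using (1), we find
$$\mathbb E\,a^{-1/2}\le Cd^{-1/4}\,\mathbb E\big[\|\zeta'\|_2^{-1}\|L^\dagger\|_F^{-1/2}\big]\le Cd^{1/4}\,\mathbb E\|L^\dagger\|_F^{-3/2}\le Cd^{1/4}n^{-3/4}.\tag{7}$$

By (5)–(7) and the Cauchy–Schwarz inequality, $\mathbb E\hat R^{1/4}\le Cn^{-1/4}$. Jensen's inequality gives $\mathbb E\hat R^{-1}\ge n/C$. With (2), this proves Theorem 5.1(2).

### 5.4 Precision and cost

Let $\Omega$ be $1$ plus the Euclidean norm of the vector of all coefficients of $f$, $g$ and $q$.

**Lemma 5.4.** *There is a circuit for $F$ and $\mathrm dF$ of size $N(\log N)^{O(1)}$ and depth $O(\log N)$. For $|s|\le2$, its node values at $(s,z)$ are at most $N^{O(1)}\,\Omega\max(1,\|z\|_2^D)$.*

*Proof.* We have $|w_\alpha|\le\|z\|_2^{|\alpha|}$. For $|\alpha|=k\ge2$, Vandermonde's identity gives
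$$\frac{k!}{\alpha!}=\sum_{\alpha'+\alpha''=\alpha,\ |\alpha'|=\lfloor k/2\rfloor}\frac{|\alpha'|!}{\alpha'!}\,\frac{|\alpha''|!}{\alpha''!}.$$
This sum has at most $N$ terms. Its largest term yields $w_\alpha=c_\alpha' w_{\alpha'}w_{\alpha''}$ with $1\le c'_\alpha\le\sqrt N$. Repeated halving computes all $w_\alpha$ of degrees $d_i$ and $d_i-1$ with $O(N\log D)$ nodes and depth $O(\log D)$.

Next, $\partial_jw_\alpha=\sqrt{|\alpha|\alpha_j}\,w_{\alpha-e_j}$, and at most $\min(n+1,|\alpha|)=O(\log N)$ of these derivatives are nonzero. Balanced sums complete the circuit. ∎

**Lemma 5.5.** *There is an absolute constant $b\in(0,1]$ such that, for fixed $|s|\le2$ and a uniformly chosen zero $z$ of $F_s$, we have $\mathbb E\,\kappa(s,z)^b\le N^{O(1)}$.*

*Proof.* The system $f_s=(1-s)g+sf$ is a standard Gaussian system multiplied by a factor between $1/\sqrt2$ and $\sqrt{13}$. Let $\zeta$ and $L$ be attached to this standard system as in Section 5.1. Then $z=\gamma^{-1/D}\zeta$, where $\gamma=q(\zeta)$ is a standard Gaussian. Put $\Gamma=\max(|\gamma|,|\gamma|^{-1})$. The node values are at most $N^{O(1)}\Omega\Gamma$.

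To solve $\mathrm dF_s(z)u=(u_0,u_1)$, write $u=\lambda z+u^\perp$ with $u^\perp\perp z$. Euler's identity gives $\mathrm df_s(z)u^\perp=u_1$ and $D\lambda=u_0-\mathrm dq(z)u^\perp$. The first equation gives $\|u^\perp\|_2\le\sqrt2\,\Gamma\|L^\dagger\|_F\|u_1\|_2$, and the second then bounds $\lambda$. Hence
$$\kappa(s,z)\le\big(N\,\Omega\,\Gamma\,(1+\|L^\dagger\|_F)\big)^{O(1)}.$$
Each factor has expectation $N^{O(1)}$, so Hölder's inequality concludes. ∎

Let $\mathcal U$ be the union of the discs $|s-t|<R(t)$, for $t\in[0,1]$. The extension of $Z$ to $\mathcal U$ is single-valued. Its value at $s$ is obtained by continuing along the real axis to the point of $[0,1]$ nearest to $s$, and then straight to $s$. This route depends only on $s$, so distinct start zeros give distinct zeros of $F_s$. Lemma 5.5 therefore gives
$$\mathbb E\int_{\mathcal U}\kappa(s,Z_s)^b\le N^{O(1)}.\tag{8}$$

Let $R_{\min}=\min R$. Since $R$ is $1$-Lipschitz, $R_{\min}^{-1/2}\le6\int_0^1R^{-3/2}$. By (4), $\mathbb E\,R_{\min}^{-1/2}\le N^{O(1)}$.

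Let $K^*$ be the supremum of $\kappa(s,Z_s)$ over the discs $|s-t|<R(t)/2$, so that $\ell_{K^*}\le2\ell$. The function $\kappa(s,Z_s)^b$ is subharmonic on $\mathcal U$, being a maximum of powers of moduli of holomorphic functions. Thus
$$(K^*)^b\le\frac4{\pi R_{\min}^2}\int_{\mathcal U}\kappa(s,Z_s)^b .$$
With (8) and the Cauchy–Schwarz inequality, this gives $\mathbb E\,(K^*)^{b/8}\le N^{O(1)}$. Consequently $\mathbb E(\log K^*)^9=O((\log N)^9)$.

Take $K=\max(K^*,\kappa_0)$ and $p^*=p_K\le(\log N)^{O(1)}\log K^*$. Theorem 4.1(1) gives the step count. Since $n^3\le2N$, Theorem 4.1(2) bounds the cost by $\ell\,N(\log N)^{O(1)}(\log K^*)^3$. By (4) and Jensen's inequality, $\mathbb E\,\ell^{3/2}=O(\beta^{3/4})$. Hölder's inequality with exponents $\frac32$ and $3$ completes the proof of Theorem 5.1.

## 6 Hardness

We now show that a well-conditioned path can carry out a long computation. Bits are written $\pm1$, with $-1$ for true. A *reversible circuit* is a sequence of gates, each of which flips a target bit when all of its control bits are true. A gate has at most two control bits.

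**Theorem 6.1.** *Let $\Pi$ be a reversible circuit with $G$ gates on $m$ bits. Let $b\in\{\pm1\}^m$, and let $T\ge1$ be given in binary. In polynomial time, one can build an instance of path tracking with dyadic data, and a number $K=(2mGT)^{O(1)}$, such that:*

1. *$1\in I$, $K\ge\kappa_0$ and $\ell_K=O(TG^9)$;*
2. *$\Pi^T(b)$ can be read from any Moore box associated with $Z_1$.*

*Proof.* Let gate $j$ have target $i_j$, and let $c_j(x)$ be the product of $(1-x_k)/2$ over its controls $k$. For $\sigma\in\mathbb C^G$, define
$$\Phi_\sigma(x)_i=x_i^2-1-\sum_{j:\ i_j=i}(\sigma_j-1)\,c_j(x),\qquad1\le i\le m.$$
Cut the unit circle into $G$ equal arcs, starting at $1$. Put $\psi_j(\omega)=\omega^G$ on the $j$-th arc, and $\psi_j=1$ elsewhere. The functions $\psi_j$ are $G$-Lipschitz.

Follow a zero $\xi$ of $\Phi_{\psi(\omega)}$, starting in $\{\pm1\}^m$, while $\omega$ crosses the $j$-th arc. If $c_j(\xi)=0$, nothing moves. If $c_j(\xi)=1$, the coordinate $\xi_{i_j}$ is a square root of $\psi_j(\omega)$, so it changes sign, and the other coordinates stay fixed. One full turn therefore applies $\Pi$.

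Along this path, all $|\xi_i|$ equal $1$. The Jacobian matrix is $\operatorname{diag}(2\xi_i)$ plus at most two off-diagonal entries of modulus at most $1$, both in the same row. Its inverse is thus bounded by an absolute constant. The norm of $\Phi_\sigma(\xi)$ is at most $\sum_j|\sigma_j-\psi_j(\omega)|$, and moving to $(\sigma,x)$ changes the Jacobian matrix by $O(\|x-\xi\|+\sum_j|\sigma_j-\psi_j(\omega)|)$. So there are absolute constants $r_1,\epsilon_1>0$ such that
$$\big(\xi,\ r_1,\ \mathrm d\Phi_{\psi(\omega)}(\xi)^{-1}\big)\text{ is a }\tfrac12\text{-Moore box for }\Phi_\sigma\quad\text{whenever}\quad\sum_j|\sigma_j-\psi_j(\omega)|\le\epsilon_1.\tag{9}$$

The Fejér mean of degree $E$ approximates $\psi_j$ within $O(G/\sqrt E)$. Take $E=O(G^4)$, round the coefficients, and adjust the constant term. In polynomial time, this gives Laurent polynomials $\tilde\psi_j$ with bounded dyadic coefficients such that $\tilde\psi_j(1)=1$ and $|\tilde\psi_j-\psi_j|\le\epsilon_1/(2G)$ on the circle.

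The system $F_t$, in the unknowns $(x,y,y')$, is
$$\Phi_{\tilde\psi(\omega)}(x)=0,\qquad(1-it)y=1+it,\qquad(1+it)y'=1-it.$$
Here $\omega$ stands for $y^{4T}$ and $\omega^{-1}$ for $y'^{4T}$, both computed by binary powering. As $t$ goes from $0$ to $1$, $y$ makes a quarter turn, so $\omega$ makes $T$ turns.

Moving $t$ by a complex amount of modulus at most a small multiple of $1/(TGE^2)$ changes each $\tilde\psi_j(\omega)$ by at most $\epsilon_1/(2G)$. By (9), the zero starting at $(b,1,1)$ follows $\xi$, and extends holomorphically to discs of that radius. On these discs, the Jacobian matrix of $F$ is block triangular with boundedly invertible diagonal blocks, and all node values are $(2mGT)^{O(1)}$. This gives the bound on $\ell_K$. For the start box, take the center $(b,1,1)$, the exact inverse Jacobian matrix, which is dyadic, and a radius $(2mGT)^{-O(1)}$.

The zeros of $F_1$ are the points $(x,i,-i)$ with $x\in\{\pm1\}^m$, and $Z_1=(\Pi^T(b),i,-i)$. Consider a box that contains $Z_1$ and no other zero. The real parts of the first $m$ coordinates of its center have the signs of $\Pi^T(b)$, since otherwise flipping one sign would give a second zero in the box. ∎

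**Corollary 6.2.** *Consider any algorithm that tracks paths correctly, even if it is given a number $K\ge\kappa_0$ with $\ell_K<\infty$. Let $S'$ be the bit size of its input.*

1. *If it runs in time $(S'\log K)^{O(1)}$, then $\mathrm P=\mathrm{PSPACE}$.*
2. *If it runs in time $\ell_K^{1-\epsilon}(S'\log K)^{O(1)}$ for some $\epsilon>0$, then the strong exponential time hypothesis is false.*

*Proof.* Computing $\Pi^T(b)$ from $(\Pi,T,b)$ is PSPACE-hard [10], which gives (1).

For (2), let $\varphi$ be a CNF formula in $k$ variables. Consider the bijection $(j,a)\mapsto(j+1,a+\varphi(j))$ of $\mathbb Z/2^k\times\mathbb Z/2^{k+1}$. It has a reversible circuit of polynomial size whose auxiliary bits are restored after use (see [10]). Its $2^k$-th iterate at $(0,0)$ counts the satisfying assignments of $\varphi$. By Theorem 6.1, satisfiability would be decided in time $2^{(1-\epsilon)k}$ times a polynomial in the size of $\varphi$. This contradicts the hypothesis [15]. ∎

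## References

1. D. Armentano, C. Beltrán, P. Bürgisser, F. Cucker, M. Shub. Condition length and complexity for the solution of polynomial systems. *Found. Comput. Math.* 16 (2016).
2. C. Beltrán, A. Leykin. Robust certified numerical homotopy tracking. *Found. Comput. Math.* 13 (2013).
3. C. Beltrán, L. M. Pardo. Fast linear homotopy to find approximate zeros of polynomial systems. *Found. Comput. Math.* 11 (2011).
4. O. Bournez, D. S. Graça, A. Pouly. On the complexity of solving initial value problems. *Proc. ISSAC 2012*.
5. P. Bürgisser, F. Cucker. *Condition: The Geometry of Numerical Algorithms*. Springer, 2013.
6. M. Burr, F. Krahmer, C. Yap. Continuous amortization: a non-probabilistic adaptive analysis technique. ECCC TR09-136, 2009.
7. D. V. Chudnovsky, G. V. Chudnovsky. Computer algebra in the service of mathematical physics and number theory. In *Computers in Mathematics*, Dekker, 1990.
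8. J.-P. Dedieu, G. Malajovich, M. Shub. Adaptive step-size selection for homotopy methods to solve polynomial equations. *IMA J. Numer. Anal.* 33 (2013).
9. T. Duff, K. Lee. Certified homotopy tracking using the Krawczyk method. *Proc. ISSAC 2024*.
10. D. Eppstein. The complexity of iterated reversible computation. *TheoretiCS* 2 (2023), article 10.
11. P. W. Goldberg, C. H. Papadimitriou, R. Savani. The complexity of the homotopy method, equilibrium selection, and Lemke–Howson solutions. *ACM Trans. Econ. Comput.* 1 (2013).
12. A. Guillemot, P. Lairez. Validated numerics for algebraic path tracking. *Proc. ISSAC 2024*, 36–45.
13. O. H. Hald. On a Newton–Moser type method. *Numer. Math.* 23 (1975).
14. J. van der Hoeven. Reliable homotopy continuation. HAL hal-00589948v4, 2015.
15. R. Impagliazzo, R. Paturi. On the complexity of $k$-SAT. *J. Comput. Syst. Sci.* 62 (2001).
16. M.-H. Kim, M. Martens, S. Sutherland. Geometry of polynomials and root-finding via path-lifting. arXiv:0903.3674.
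17. P. Lairez. Rigid continuation paths I. Quasilinear average complexity for solving polynomial systems. *J. Amer. Math. Soc.* 33 (2020), 487–526.
18. K. Lee. A priori bounds for certified Krawczyk homotopy tracking. arXiv:2512.01355, 2025.
19. M. Shub. Complexity of Bezout's theorem VI: geodesics in the condition (number) metric. *Found. Comput. Math.* 9 (2009).
20. M. Shub, S. Smale. Computational complexity: on the geometry of polynomials and a theory of cost I. *Ann. Sci. École Norm. Sup.* 18 (1985).
21. S. Telen, M. Van Barel, J. Verschelde. A robust numerical path tracking algorithm for polynomial homotopy continuation. *SIAM J. Sci. Comput.* 42 (2020).
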